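\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{\bf Bistable pulsating waves in incompressible flows of arbitrary strength: existence, speed and quenching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bistable fronts advected by a periodic incompressible flow of zero mean and arbitrary size. In the plane, moving pulsating waves exist in all directions once the period $L$ is below a threshold that depends only on the reaction. Their speed is $(c_0+O(L))\sqrt{D_e}$ uniformly over all flows, where $D_e$ is the effective diffusivity. For cellular flows of any period, we determine the outcome at large amplitude: the state left behind the front is selected by maximizing a function of one variable, built from a cell problem with hysteresis. It follows that strong cellular flows can stop a bistable front in every direction, a phenomenon observed numerically by Xin and Zhu in 1995. For the standard cellular flow with large cells we find the exact threshold between quenching and invasion, and we show that every bistable reaction is quenched by some cellular flow. In dimension three and higher, the uniform small-period result is false.
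\end{abstract}

\section{Introduction and main results}

Stirring is usually expected to help a reaction front. For combustion and KPP reactions this is a theorem: a planar periodic flow multiplies the speed by a factor comparable to the square root of its effective diffusivity. A bistable front is different, because dilution pushes the solution into the range where the reaction is negative. We examine this competition for the equation
\begin{equation}\label{eq}
u_t=\Delta u+B(x)\cdot\nabla u+f(u),\qquad x\in\R^N.
\end{equation}
By a \emph{flow of period $L$} we mean a smooth $L\Z^N$-periodic vector field $B$ with $\nabla\cdot B=0$ and $\av{B}=0$, where $\av{\cdot}$ is the average over a period. No bound on $B$ is imposed. We take $N=2$ except in Theorem \ref{thm-3d}. The reaction $f\in C^3(\R)$ has bounded derivatives and satisfies
\begin{equation}\label{stab}
f(0)=f(1)=0,\qquad f'\le-\gamma_0\ \hbox{ on }(-\infty,\delta_0]\cup[1-\delta_0,\infty)
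\end{equation}
for some $\gamma_0>0$ and $\delta_0\in(0,1/2)$.

\begin{definition}\rm
Let $e$ be a unit vector. A function $0\le u_0\le1$ is {\bf front-like} if it tends uniformly to $1$ as $x\cdot e\to-\infty$ and to $0$ as $x\cdot e\to+\infty$. A {\bf moving pulsating wave} is an entire solution $\phi(x\cdot e-ct,x/L)\in(0,1)$ of \eqref{eq} with $c\ne0$, where $\phi(\xi,y)$ is $\Z^N$-periodic in $y$ and tends to $1$ and $0$ as $\xi\to-\infty$ and $\xi\to+\infty$, uniformly in $y$. A {\bf standing transition wave} is a front-like stationary solution.
\end{definition}

For combustion and KPP reactions, pulsating waves exist in every flow \cite{bh02}. Novikov and Ryzhik \cite{nr} obtained the KPP speed in a cellular flow of amplitude $a$, which is of order $a^{1/4}$ up to logarithms. Zlato\v s \cite{z} proved the comparison with the effective diffusivity quoted above, and showed that it fails when $N\ge3$.

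The bistable theory is much less complete. Shear flows in cylinders were treated in \cite{bn}, and the general existence theorems of \cite{du,gr} concern equations without drift. Xin \cite{x93,x00} constructed waves for small flows. Ding and Xu \cite{dx} recently allowed a general drift $B(x/L)$, for periods below a threshold that depends on the drift; see also \cite{dlx} in one dimension. Spreading results with drift, such as those of \cite{ghr}, take the existence of bistable waves as a hypothesis.

Blocking is well understood when the diffusion or the reaction is heterogeneous \cite{ke,x93,dhz,fem}. Xin and Zhu \cite{xz} found in computations that a sufficiently strong array of vortices also stops a bistable front, even with constant diffusion and a homogeneous reaction. We know of no proof of this.

We address three questions. When do waves exist for all flows at once? What does a strong cellular flow do to a front? What changes in higher dimensions?

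\subsection{Existence of moving pulsating waves, uniformly in the flow}

Write $\Lcal=\Delta+B\cdot\nabla$. Let $\chi_e$ be the periodic zero-mean solution of $\Lcal(x\cdot e+\chi_e)=0$. The effective diffusivity in the direction $e$ is
\[
D_e=\av{|e+\nabla\chi_e|^2}\ge1 .
\]
We assume in this subsection that
\begin{itemize}
\item[\bf(H1)] there is a decreasing solution of $\phi_0''+c_0\phi_0'+f(\phi_0)=0$ with $\phi_0(-\infty)=1$, $\phi_0(+\infty)=0$ and $c_0\neq0$.
\end{itemize}

\begin{theorem}\label{thm-ex}
Let $N=2$ and let {\rm(H1)} hold. There are $L_*,C>0$, depending only on $f$, with the following property. For every $L\le L_*$, every flow of period $L$ and every direction $e$, equation \eqref{eq} has a moving pulsating wave, and its speed $c_e$ satisfies
\begin{equation}\label{speed}
\Big|\frac{c_e}{\sqrt{D_e}}-c_0\Big|\le CL .
\end{equation}
\end{theorem}

The speed is unique, and so is the profile up to translation, by \cite[Theorem 1.2]{dx}. The new point is that $L_*$ and $C$ do not depend on the flow, although $D_e$ can be arbitrarily large. In particular, no flow with small cells can stop the front.

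\subsection{Selection and quenching in strong cellular flows}

We now fix an arbitrary period $L$ and take $B=a\nabla^\perp H$ with $a\to\infty$. Only \eqref{stab} is required of $f$. We call the flow \emph{cellular} if
\begin{itemize}
\item[\bf(H2)] $H$ is smooth and $L\Z^2$-periodic, the set $\Gamma=\{H=0\}$ is connected, the critical points of $H$ on $\Gamma$ are nondegenerate, and the components of $\R^2\setminus\Gamma$ (the \emph{cells}) are bounded.
\end{itemize}
Let $\Ical$ be the space of continuous periodic functions $w\in H^1_{loc}$ with $\nabla^\perp H\cdot\nabla w=0$. Such a function is constant along streamlines, so it takes a single value $w|_\Gamma$ on $\Gamma$. Let $\Ical_0$ be the subspace where this value is zero. For $U\in[0,1]$, consider the cell problem
\begin{equation}\label{cell}
w\in\Ical,\qquad w|_\Gamma=U,\qquad \av{\nabla w\cdot\nabla\varphi}=\av{f(w)\varphi}\quad\hbox{for all }\varphi\in\Ical_0 .
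\end{equation}
It may have several solutions with values in $[0,1]$. There is always a smallest one, $w_U$, which is nondecreasing in $U$ and may jump (see Section \ref{sec-s}). We define
\begin{equation}\label{M}
g(U)=\av{f(w_U)},\qquad M(U)=\int_0^Ug(V)\,dV .
\end{equation}
Neither function depends on $a$ or $e$. Let $U_*\le U^*$ be the smallest and the largest maximizer of $M$ on $[0,1]$.

\begin{theorem}\label{thm-sel}
Let {\rm(H2)} hold and let $\eps>0$. There are $a_0,c_1,c_2>0$ such that, for every $a\ge a_0$, every direction $e$ and every front-like initial datum, there is a constant $C$ for which the solution of \eqref{eq} satisfies, for all $t\ge0$:
\begin{itemize}
\item[\rm(i)] if $U^*+\eps\le1$, then $u(t,x)\le w_{U^*+\eps}(x)$ for $x\cdot e\ge C$;
\item[\rm(ii)] if $U_*\ge\eps$, then $u(t,x)\ge w_{U_*-\eps}(x)$ for $x\cdot e\le c_1\sqrt{D_e}\,t-C$;
\item[\rm(iii)] $u(t,x)\le\eps$ for $x\cdot e\ge c_2\sqrt{D_e}\,t+C$.
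\end{itemize}
\end{theorem}

When the maximizer is unique, the theorem gives a trichotomy.

\begin{corollary}\label{cor}
Suppose that $U_*=U^*$.
\begin{itemize}
\item[\rm(i)] If $U^*=0$, then for large $a$ the state $1$ advances in no direction: $u\le\delta_0$ for $x\cdot e\ge C$ and all $t \ge 0$.
\item[\rm(ii)] If $U^*=1$, then for large $a$ the state $1$ invades in every direction, with speed between $c_1\sqrt{D_e}$ and $c_2\sqrt{D_e}$.
\item[\rm(iii)] If $0<U^*<1$, the invasion is partial: $w_{U^*\pm\eps}\to w_{U^*}$ uniformly as $\eps\to0$, so the front leaves behind a state close to $w_{U^*}$.
\end{itemize}
\end{corollary}

The mechanism is the following. A strong flow turns $\Gamma$ into a network of very high conductivity, while the cells are reached only by molecular diffusion. On the scale $z=x\cdot e/\sqrt{D_e}$, the value on the network obeys $U''+g(U)=0$. A cell can remain close to $0$ even when the network around it is well above the unstable zero of $f$. Because of this hysteresis, $M(1)$ can be negative although $\int_0^1f>0$.

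We say that a flow {\bf quenches} $f$ if, in every direction, there is a standing transition wave, there is no moving pulsating wave, and every solution with front-like datum satisfies $u\le\delta_0$ for $x\cdot e\ge C$ and $u\ge1-\delta_0$ for $x\cdot e\le-C$, with $C$ independent of $t$.

\begin{theorem}\label{thm-q}
{\rm(i)} Let $H=\sin(2\pi x_1/L)\sin(2\pi x_2/L)$ and $F(u)=\int_0^uf$. Assume that $f<0$ on $(0,\theta)$, $f>0$ on $(\theta,1)$ and $F(1)>0$. Let $\beta\in(\theta,1)$ be the zero of $F$, and set
\[
J=\int_\beta^1\sqrt{F(1)-F(u)}\,du-\int_0^\beta\sqrt{-F(u)}\,du .
\]
If $J\ne0$, there is $L_0$ such that the following holds for $L\ge L_0$ and $a\ge a_0(L)$. When $J<0$, the flow quenches $f$. When $J>0$, the state $1$ invades in every direction, with speed of order $\sqrt{D_e}$.

{\rm(ii)} For every $f$ satisfying \eqref{stab}, there is a stream function satisfying {\rm(H2)} such that $a\nabla^\perp H$ quenches $f$ for all large $a$.
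\end{theorem}

For the flow in (i) one has $D_e\asymp a^{1/2}$ \cite{fp,ko}, so the invasion speed is of order $a^{1/4}$. For $f=u(1-u)(u-\theta)$, the quantity $J$ decreases with $\theta\in(0,1/2)$ and changes sign once, at a value $\theta_c$ that is numerically about $0.37$. Thus, if $\theta_c<\theta<1/2$, the same pattern of strong vortices accelerates the front without bound when the cells are small, and stops it when they are large.

\begin{remark}\rm
The amplitude $a_0$ comes from a compactness argument, and we do not identify a critical amplitude. In Corollary \ref{cor}(ii) we bound the spreading speed, but for large cells we do not prove that the invasion is carried by a single pulsating wave.
\end{remark}

\subsection{Higher dimensions}

Theorem \ref{thm-ex} is special to the plane. As in \cite{z}, the obstruction is a thin fast channel.

\begin{theorem}\label{thm-3d}
Let $N\ge3$ and let {\rm(H1)} hold. For all $L>0$, $c\in\R$ and $\eps>0$, there is a shear flow of period $L$ for which every moving pulsating wave in the direction $e_1$ has speed in $[c-\eps,c+\eps]$. In particular, the conclusion of Theorem {\rm\ref{thm-ex}} fails at every period.
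\end{theorem}

Several of our tools have a history. Maximum principles and planar continuity estimates that do not depend on a divergence-free drift appear in \cite{bknr,sssz,z}. The gain of position in Section \ref{sec-e} follows the squeezing method of Chen \cite{ch}, and the sliding step is in the spirit of \cite{bh12}. Averaged problems of the type \eqref{cell} were studied in \cite{fr,bknr}. Lemma \ref{lem-key} is a uniform resolvent counterpart of the limit theorem of Hairer, Koralov and Pajor-Gyulai \cite{hkp} for diffusion in cellular flows; we prove it directly.

\medskip
\noindent{\bf Outline of the paper.} Section \ref{sec-l} contains linear estimates that hold for all planar flows. Theorem \ref{thm-ex} is proved in Section \ref{sec-e}, Theorem \ref{thm-sel} in Section \ref{sec-s}, Theorem \ref{thm-q} in Section \ref{sec-q} and Theorem \ref{thm-3d} in Section \ref{sec-3}.

\section{Estimates for an auxiliary linear problem}\label{sec-l}

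In this section $N=2$ and the constants $C,C_0$ are independent of $B$, $L$ and $e$. We denote by $\mathbb D_r$ concentric discs of radius $r$.

\begin{lemma}\label{lem-osc}
If $|\Lcal v|\le\Lambda$ in $\mathbb D_R$ and $0<r<R$, then
\[
\osc_{\mathbb D_R}v\le\osc_{\partial\mathbb D_R}v+C\Lambda R^2,\qquad
\osc_{\mathbb D_r}v\le C\Big(\ln\frac Rr\Big)^{-1/2}\|\nabla v\|_{L^2(\mathbb D_R)}+C\Lambda R^2 .
\]
\end{lemma}

\begin{proof}
When the equation is tested against $(v-k)_+$ with $k\ge\max_{\partial\mathbb D_R}v$, the drift term vanishes. Stampacchia's truncation argument therefore gives the first bound, as for the Laplacian (see \cite{bknr}). Next,
\[
\int_r^R\Big(\osc_{\partial\mathbb D_s}v\Big)^2\frac{ds}s\le2\pi\|\nabla v\|^2_{L^2(\mathbb D_R)} .
\]
Apply the first bound in a disc $\mathbb D_s$ whose boundary oscillation does not exceed the average.
\end{proof}

We use the normalized harmonic coordinate and its energy density,
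\[
Z(x)=\frac{x\cdot e+\chi_e(x)}{\sqrt{D_e}},\qquad \rho=|\nabla Z|^2 .
\]
Thus $\Lcal Z=0$, $\av\rho=1$, and $Z(x+k)=Z(x)+k\cdot e/\sqrt{D_e}$ for $k\in L\Z^2$. Let $\psi$ be the periodic zero-mean solution of
\begin{equation}\label{psi}
\Lcal\psi=1-\rho ,
\end{equation}
and let $S_t$ be the semigroup generated by $\Lcal$.

\begin{lemma}\label{lem-Z}
The oscillation of $Z$ on any disc of radius $4L$ is at most $CL$, and
\[
\big|Z-x\cdot e/\sqrt{D_e}\big|\le CL,\qquad |\psi|\le C_0L^2 .
\]
Moreover, for $t>0$ and bounded periodic $q$,
\begin{equation}\label{heat}
S_t\big[(Z-Z(x))^2\big](x)\le2t+CL^2,\qquad |S_tq-\av q|\le CL^2t^{-1}\|q\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $Z$ follow from Lemma \ref{lem-osc}, since $\|\nabla Z\|_{L^2(\mathbb D_{8L})}\le CL$ and $\av{\chi_e}=0$. Testing \eqref{psi} against $\psi$ gives $\av{|\nabla\psi|^2}\le2\|\psi\|_\infty$. The function $\tilde\psi=\psi+\frac12(Z-Z(0))^2$ satisfies $\Lcal\tilde\psi=1$. Lemma \ref{lem-osc}, with radii $2L$ and $4L$, yields
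\[
\|\psi\|_\infty\le\osc\psi\le CL\|\psi\|_\infty^{1/2}+CL^2,
\]
so $|\psi|\le C_0L^2$. The first estimate in \eqref{heat} holds because $\Lcal[\psi+\frac12(Z-z)^2]=1$ for every constant $z$. The second is Nash's $L^1$--$L^\infty$ estimate for zero-mean functions on the torus. Its proof uses only the energy identity and $L^1$ contraction for $\Lcal$ and its adjoint, and neither involves $B$.
\end{proof}

The next lemma transfers one-dimensional barriers to \eqref{eq}.

\begin{lemma}\label{lem-tr}
Let $L\le1$, and let $\Phi(t,z)$ have $\Phi_{zz},\Phi_{zzz},\Phi_{zzzz},\Phi_{zzt}$ bounded by $\Lambda$. There are functions $\Phi^\pm(t,x)$ with $|\Phi^\pm-\Phi(t,Z)|\le C\Lambda L^2$ and
\[
\pm\big[(\partial_t-\Lcal)\Phi^\pm-(\Phi_t-\Phi_{zz})(t,Z)\big]\ge-C\Lambda L .
\]
\end{lemma}

\begin{proof}
By \eqref{psi},
\[
(\partial_t-\Lcal)(\Phi+\psi\Phi_{zz})-(\Phi_t-\Phi_{zz})=\psi\Phi_{zzt}-2\Phi_{zzz}\nabla\psi\cdot\nabla Z-\psi\rho\,\Phi_{zzzz}.
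\]
The right side is bounded by $(1+C_0)\Lambda(L\rho+L^{-1}|\nabla\psi|^2+L)$. The function $\omega=(1+C_0)L\psi-\psi^2/(2L)$ is $O(L^3)$ and satisfies
\[
-\Lcal\omega=\big((1+C_0)L-\psi/L\big)(\rho-1)+L^{-1}|\nabla\psi|^2\ge L\rho+L^{-1}|\nabla\psi|^2-CL .
\]
Take $\Phi^\pm=\Phi+\psi\Phi_{zz}\pm(1+C_0)\Lambda\omega$.
\end{proof}

\section{Existence of pulsating waves: Proof of Theorem \ref{thm-ex}}\label{sec-e}

Replacing $(u,e)$ by $(1-u,-e)$ if necessary, we assume $c_0>0$. Every smallness condition on $L$ below depends only on $f$.

Let $v$ solve $v_t=v_{zz}+f(v)$ with datum in $C^5_b(\R)$. Adding $\pm CLe^{Ct}$ to the functions of Lemma \ref{lem-tr} gives sub- and supersolutions of \eqref{eq}. Hence
\begin{equation}\label{cmp}
u(0,\cdot)\ge v(0,Z)\quad\Longrightarrow\quad u(t,\cdot)\ge v(t,Z)-C_TL\quad\hbox{for }0\le t\le T,
\end{equation}
where $C_T$ depends only on $f$, $T$ and $\|v(0,\cdot)\|_{C^5}$. The symmetric upper bound also holds.

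\medskip
{\bf Step 1:} A gain of position for the homogeneous equation.

By the barriers of Fife and McLeod \cite{fm}, there are $\delta_1,C_1,\nu>0$ such that, for $\delta\le\delta_1$,
\begin{equation}\label{FM}
v(0,\cdot)\ge\phi_0-\delta\quad\Longrightarrow\quad v(t,z)\ge\phi_0(z-c_0t+C_1\delta)-\delta e^{-\nu t},
\end{equation}
and symmetrically from above. Fix $z_0>0$ with $\phi_0(z_0)\le1/10$ and $\phi_0(-z_0)\ge9/10$. Fix a smooth $b\not\equiv0$ supported in $(z_0,z_0+1)$, with $0\le b\le1/10$.

The solution issued from $\phi_0+b$ is strictly above $\phi_0(z-c_0)$ at time $1$. Since $|\phi_0'|\le1/(4C_1)$ outside a compact set, this solution is above $\phi_0(z-c_0-\sigma)-\sigma/(4C_1)$ at time $1$ for all small $\sigma>0$. Fix such a $\sigma$, then take $\delta<\delta_0/4$ small and $T\ge\sigma/c_0$ large. By continuous dependence and \eqref{FM},
\begin{align}
v(0,\cdot)=\phi_0-2\delta&\ \Longrightarrow\ v(T,z)\ge\phi_0(z-c_0T+\sigma/8)-\delta/2,\label{g1}\\
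v(0,\cdot)=\phi_0+b-2\delta&\ \Longrightarrow\ v(T,z)\ge\phi_0(z-c_0T-\sigma/2)-\delta/2.\label{g2}
\end{align}
We may assume that the mirror statements hold for the data $\phi_0+2\delta$ and $\phi_0-b(-\,\cdot)+2\delta$.

\medskip
{\bf Step 2:} A solution of bounded width.

Let $u$ solve \eqref{eq} with $u(0,\cdot)=\phi_0(Z)$. By comparison,
\begin{equation}\label{mono}
u(t,x+k)\le u(t,x)\quad\hbox{for }k\in L\Z^2\hbox{ with }k\cdot e\ge0 .
\end{equation}
Set $t_n=n(T+L)$ and
\[
X_n^-=\sup\{s:u(t_n,\cdot)\ge\phi_0(Z-s)-\delta\},\qquad X_n^+=\inf\{s:u(t_n,\cdot)\le\phi_0(Z-s)+\delta\}.
\]
For small $L$, \eqref{cmp} shows that the same bounds hold at time $t_n+L$ with $2\delta$ in place of $\delta$. Then \eqref{cmp} and \eqref{g1} give
\begin{equation}\label{adv}
X_{n+1}^-\ge X_n^-+c_0T-\sigma/8,\qquad X_{n+1}^+\le X_n^++c_0T+\sigma/8 .
\end{equation}

Suppose that $X_n^+-X_n^-\ge2z_0+4$, and let $m$ be the midpoint of these two numbers. Choose a period square on which $|Z-m|\le CL$. Let $E$ be the periodic extension of the part of this square where $u(t_n,\cdot)\ge1/2$.

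Assume first that $\av{\one_E}\ge1/2$. By \eqref{mono}, $u(t_n,\cdot)\ge\frac12\one_E$ on $\{Z\le m-1/2\}$. We have $f(u)\ge-Cu$. Hence \eqref{heat} and Chebyshev's inequality give, on $\{Z\le m-1\}$,
\[
u(t_n+L,\cdot)\ge\tfrac12e^{-CL}S_L\big[\one_E-\one_{\{Z>m-1/2\}}\big]\ge\tfrac12e^{-CL}\big(\tfrac12-CL\big)\ge\tfrac15 .
\]
Therefore $u(t_n+L,\cdot)\ge(\phi_0+b)(Z-X_n^-)-2\delta$, and \eqref{g2} yields $X_{n+1}^-\ge X_n^-+c_0T+\sigma/2$. If $\av{\one_E}<1/2$, the same argument applied to $1-u$ gives $X_{n+1}^+\le X_n^++c_0T-\sigma/2$.

In both cases $X^+-X^-$ decreases, so it is bounded above for all $n$. It is bounded below by the definition of $X^\pm$. Put $\xi(t)=\sqrt{D_e}X_n^-$ on $[t_n,t_{n+1})$. By \eqref{cmp}, \eqref{FM} and \eqref{adv}, there are $c',C'>0$, which may depend on the flow, such that
\begin{equation}\label{class}
\left\{\begin{aligned}
&u\ge1-\delta_0\ \hbox{ for }x\cdot e\le\xi(t)-C',\qquad u\le\delta_0\ \hbox{ for }x\cdot e\ge\xi(t)+C',\\
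&c'\tau-C'\le\xi(t+\tau)-\xi(t)\le C'(\tau+1)\ \hbox{ for }\tau\ge0 .
\end{aligned}\right.
\end{equation}
Translating in time, and by lattice vectors along the interface, we obtain in the limit an entire solution $v$ with values in $[0,1]$ that satisfies \eqref{class} for some $\xi:\R\to\R$. Further limits of this kind have the same property.

\medskip
{\bf Step 3:} Sliding.

Let $v_1,v_2$ be entire solutions with values in $[0,1]$. Suppose that, wherever $v_1<v_2$, both values lie in $[0,\delta_0]$ or both lie in $[1-\delta_0,1]$. Then $v_1\ge v_2$ everywhere. Indeed, $(v_2-v_1)_+$ is a bounded entire subsolution of $w_t=\Lcal w-\gamma_0w$.

Fix $k\in L\Z^2$ and set $v^\tau(t,x)=v(t+\tau,x+k)$. By \eqref{class} and this principle, $v^\tau\ge v$ for large $\tau$. The inequality fails for very negative $\tau$, so there is a least $\tau_*$ for which it holds. Choose a strip $|x\cdot e-\xi(t)|\le C''$ so wide that $v\le\delta_0$ ahead of it, and $v^\tau\ge1-\delta_0$ behind it for $|\tau-\tau_*|\le1$.

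The infimum of $v^{\tau_*}-v$ on the strip is zero. Otherwise uniform continuity and the principle above would allow us to decrease $\tau_*$. Translate along a minimizing sequence and pass to the limit. By the strong maximum principle, the new solution, still called $v$, satisfies $v^{\tau_*}\equiv v$.

We do this for $k=Le_1$ and then for $k=Le_2$; the first identity survives the second limit. We obtain $v(t+\tau(k),x+k)=v(t,x)$ for all $k\in L\Z^2$, with $\tau$ linear. By \eqref{class}, $\xi(\tau(k))-k\cdot e$ is bounded. Hence $\tau$ is bounded on $\{|k\cdot e|\le L\}$ and tends to $+\infty$ with $k\cdot e$, which forces $\tau(k)=k\cdot e/c$ for some $c>0$.

Thus $v=\phi(x\cdot e-ct,x/L)$ with $\phi$ periodic in its second variable. By \eqref{stab}, an entire solution with values in $[0,\delta_0]$ is $0$, and one with values in $[1-\delta_0,1]$ is $1$. So $\phi$ has the required limits, and $0<\phi<1$ by the strong maximum principle.

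\medskip
{\bf Step 4:} The speed.

Let $\Phi=\phi_0(z-(c_0+\Lambda_2L)t-s)+\Lambda_1L$. If $\Lambda_2$ is large compared with $\Lambda_1$ and $L$ is small, then \eqref{stab} gives
\[
\Phi_t-\Phi_{zz}-f(\Phi)=\Lambda_2L|\phi_0'|+f(\phi_0)-f(\phi_0+\Lambda_1L)\ge\gamma_0\Lambda_1L .
\]
For large $\Lambda_1$, the function $\Phi^+$ of Lemma \ref{lem-tr} is therefore a supersolution of \eqref{eq}. It lies above $v$ at $t=0$ when $s$ is large. Hence $c\le(c_0+\Lambda_2L)\sqrt{D_e}$. The lower bound is symmetric, and Theorem \ref{thm-ex} is proved.\qed

\section{Strong cellular flows: Proof of Theorem \ref{thm-sel}}\label{sec-s}

Here $H$ and $L$ are fixed and $B=a\nabla^\perp H$. Constants do not depend on $a$ or $e$, and $o(1)$ tends to zero as $a\to\infty$, uniformly in $x$ and $e$. Set
\[
K=1+\|f'\|_\infty,\qquad f_K(u)=f(u)+Ku,\qquad R=(K-\Lcal)^{-1}.
\]
The function $f_K$ is strictly increasing, and $R$ is a positive operator on bounded functions. We will often use
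\begin{equation}\label{RL}
|R\Lcal\varphi|=|KR\varphi-\varphi|\le2\|\varphi\|_\infty .
\end{equation}
For instance, \eqref{psi} gives $R\rho\le C$.

\subsection{The averaged linear problem}

Let $\hat Z$ be the mean of $Z$ on each cell, with $\hat Z=Z$ on $\Gamma$.

\begin{lemma}\label{lem-a}
We have $\delta_a:=\|Z-\hat Z\|_\infty=o(1)$, and $R[\one_{\{|H|\ge s\}}\rho]=o(1)$ for every $s>0$.
\end{lemma}

\begin{proof}
Take $a_n\to\infty$ and arbitrary directions $e_n$. By Lemma \ref{lem-osc}, with radii $r$ and $\sqrt r$, the functions $Z$ are equicontinuous. Along a subsequence they converge locally uniformly, and weakly in $H^1_{loc}$, to some $Z_\infty$. Dividing $\Lcal Z=0$ by $a_n$ gives $\nabla^\perp H\cdot\nabla Z_\infty=0$, so $Z_\infty$ is constant on $\Gamma$.

For a cell $Q$, test $\Lcal Z=0$ against $\varphi=(Z_\infty-Z_\infty|_\Gamma)\one_Q$. The drift term vanishes because $B\cdot\nabla\varphi=0$. In the limit we get $\int_Q|\nabla Z_\infty|^2=0$. Since $Z-\hat Z$ is periodic, $\delta_a=o(1)$.

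Let $\eta$ be a smooth function of $H$ that vanishes near $\Gamma$ and equals $1$ on $\{|H|\ge s\}$. Since $B\cdot\nabla\eta=0$, Young's inequality gives
\[
\Lcal\big[\eta^2(Z-\hat Z)^2\big]\ge\eta^2\rho-C\delta_a^2 .
\]
The second claim now follows from \eqref{RL}.
\end{proof}

\begin{lemma}\label{lem-b}
Let $q$ be continuous and periodic, and let $\sigma\in\R$. Then $b_a=R[q+\sigma\rho]$ converges uniformly to the unique $b\in\Ical$ such that
\begin{equation}\label{weak}
\av{\nabla b\cdot\nabla\varphi+Kb\varphi}=\av{q\varphi}+\sigma\varphi|_\Gamma\quad\hbox{for all }\varphi\in\Ical .
\end{equation}
The modulus of continuity and the $H^1$ norm of $b$ are controlled by $\|q\|_\infty+|\sigma|$. Moreover,
\begin{equation}\label{negl}
R\big[\,|b_a-b|_\Gamma|\,\rho+|\nabla Z\cdot\nabla b_a|\,\big]=o(1).
\end{equation}
\end{lemma}

\begin{proof}
The functions $b_a$ are bounded, and so is $\av{|\nabla b_a|^2}$, by the energy identity. For each $x_0$, the function $b_a+\frac\sigma2(Z-Z(x_0))^2$ has a bounded image under $\Lcal$. Lemma \ref{lem-osc} thus gives equicontinuity.

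As in Lemma \ref{lem-a}, every limit $b$ belongs to $\Ical$. That lemma also gives $\av{\one_{\{|H|\ge s\}}\rho}=o(1)$, so $\av{\rho\varphi}\to\varphi|_\Gamma$ for $\varphi\in\Ical$. Testing against $\varphi$ and passing to the limit, we obtain \eqref{weak}. Uniqueness follows by testing against the difference of two solutions.

Given $\eps>0$, choose $s$ so that $|b_a-b|_\Gamma|\le\eps$ on $\{|H|\le s\}$ for large $a$. By Lemma \ref{lem-a}, the first term in \eqref{negl} is at most $C\eps+o(1)$. For a $C^2$ function $\Psi$ we have
\[
\Psi''(b_a)|\nabla b_a|^2=\Lcal\Psi(b_a)-\Psi'(b_a)(Kb_a-q-\sigma\rho).
\]
Taking $\Psi(v)=v^2$ and using \eqref{RL} gives $R[|\nabla b_a|^2]\le C$. Now take $\Psi$ convex, with $\Psi(b|_\Gamma)=0$, $|\Psi'|\le2\eps$, and $\Psi''\ge1$ within distance $\eps$ of $b|_\Gamma$. This gives $R[\one_{\{|H|\le s\}}|\nabla b_a|^2]\le C\eps$.

Apply the Cauchy--Schwarz inequality for $R$ separately on $\{|H|\le s\}$ and on its complement. The second term in \eqref{negl} is then at most $C\sqrt\eps+o(1)$.
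\end{proof}

The solution of \eqref{weak} with $(q,\sigma)=(0,1)$ has $b|_\Gamma=\av{|\nabla b|^2+Kb^2}>0$. So there is $\kappa>0$ such that the solution $h$ for $(0,\kappa)$ equals $1$ on $\Gamma$. Testing \eqref{weak} against $1$ gives $\kappa=K\av h$. Testing against $h$ gives, for general data,
\begin{equation}\label{trace}
\kappa\,b|_\Gamma=\av{qh}+\sigma .
\end{equation}
Let $Gq\in\Ical_0$ be the solution for $(q,-\av{qh})$. The operator $G$ is compact on continuous periodic functions, and $KG1=1-h$. It is positive, as one sees by testing against the negative part of $Gq$.

We also have $\min h>0$. Indeed, let $\Lcal\tau=-1$ in a disc containing a cell $Q$, with $\tau=0$ on the boundary of the disc. By Lemma \ref{lem-osc}, $0\le\tau\le C$. Since $(K-\Lcal)e^{-K\tau}\le0$, comparison with $R[\kappa\rho]$ in $Q$ gives $h\ge e^{-KC}$.

Problem \eqref{cell} is equivalent to
\begin{equation}\label{fix}
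w=Uh+Gf_K(w).
\end{equation}
For $U\in[0,1]$, the iteration started from $0$ increases to the smallest solution $w_U$, which is nondecreasing in $U$. We use the same notation for the limit of the iteration started from $1$ when $U\in(1,2]$, and from $-1$ when $U\in[-1,0)$. We extend $g$ and $M$ by \eqref{M}.

In the first case $1\le w_U\le U$ and $g(U)<0$. In the second case $w_U\le0$ and $g(U)\ge0$. For $U\in[0,1]$, every solution of \eqref{fix} is nonnegative because $f>0$ on $(-\infty,0)$, so the iteration from $-1$ also converges to $w_U$.

A solution of \eqref{fix} solves \eqref{weak} with $q=f_K(w)$. Testing against $1$ identifies $\sigma=-\av{f(w)}$, and \eqref{trace} becomes
\begin{equation}\label{gam}
g(U)+\kappa U=\av{f_K(w_U)h}.
\end{equation}
Thus $g(U)+\kappa U$ is nondecreasing, and $g$ can only jump upward.

\subsection{Slowly modulated data}

\begin{lemma}\label{lem-key}
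Let $z\mapsto q(z,\cdot)$ be a monotone map from $\R$ into a compact set of continuous periodic functions. Let $U$ be the bounded solution of
\begin{equation}\label{slow}
-U''+\kappa U=\av{q(z,\cdot)h},
\end{equation}
and set $W(z,\cdot)=U(z)h+Gq(z,\cdot)$. Then, uniformly in $s\in\R$,
\[
R\big[q(\hat Z-s,\cdot)\big](x)=W(\hat Z(x)-s,x)+o(1).
\]
\end{lemma}

\begin{proof}
None of the estimates depends on $s$, so we take $s=0$. The map $q$ is a uniform limit of step functions, and both sides are linear and continuous in $q$. It suffices to treat $q(z,x)=\one_I(z)q_0(x)$, where $q_0\ge0$ and $I$ is an interval, possibly unbounded or reduced to a point. Set
\[
h_a=R[\kappa\rho],\qquad v_a=R[q_0-\av{q_0h}\rho].
\]
By Lemma \ref{lem-b}, $h_a\to h$ and $v_a\to Gq_0$ uniformly.

First replace $\one_I$ by a smooth function $\alpha$, constant near $\pm\infty$, and let $U_\alpha$ solve the corresponding equation \eqref{slow}. For $\Psi=U_\alpha(Z)h_a+\alpha(Z)v_a$ we compute
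\[
(K-\Lcal)\Psi-\alpha(Z)q_0=-\rho\big[U_\alpha''(h_a-1)+\alpha''v_a\big]-2\nabla Z\cdot\big(U_\alpha'\nabla h_a+\alpha'\nabla v_a\big).
\]
By \eqref{negl}, $R[\alpha(Z)q_0]=\Psi+o(1)$. On $\Gamma$ this equals $U_\alpha(Z)+o(1)$.

Now choose smooth $\alpha_\pm$, arbitrarily close to $\one_I$ in $L^1(\R)$, such that $\alpha_-(Z)\le\one_I(\hat Z)\le\alpha_+(Z)$ for large $a$. The functions $U_{\alpha_\pm}$ are then uniformly close to $U$. By positivity of $R$,
\[
R[\one_I(\hat Z)q_0]=U(Z)+o(1)\quad\hbox{on }\Gamma .
\]

Finally, take a cell $Q$ on which $\hat Z=z$. The function
\[
\Xi=R[\one_I(\hat Z)q_0]-U(z)h_a-\one_I(z)v_a
\]
is $o(1)$ on $\partial Q$ and satisfies $|(K-\Lcal)\Xi|\le C\rho$ in $Q$. Also $(K-\Lcal)[\delta_a^2-(Z-z)^2]\ge2\rho$ in $Q$. The maximum principle gives $\Xi=o(1)$, uniformly over all cells.
\end{proof}

\subsection{Construction of the barriers}

\begin{proof}[Proof of Theorem {\rm\ref{thm-sel}}]
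(i) Since $M$ decreases strictly on $[1,2]$, its largest maximizer on $[0,2]$ is $U^*$. For small $\mu>0$, let $V_0$ be the largest maximizer of $M_\mu(V)=M(V)+\mu V$ on $[0,2]$. Then $V_0\ge U^*$, and $V_0\to U^*$ as $\mu\to0$. Fix $\mu$ so that $V_0<U^*+\eps$ and $g(2)+\mu\le0$.

By \eqref{gam}, $g(V)\ge-\kappa V$ for $V\ge0$, so $V_0>0$. Because $g$ only jumps upward, it is continuous at the interior maximum $V_0$, and $g(V_0)=-\mu$.

Define $V(z)=2$ for $z\le0$. For $z>0$, let $V$ decrease according to
\[
V'=-\sqrt{2\big(M_\mu(V_0)-M_\mu(V)\big)},
\]
and remain equal to $V_0$ if it reaches this value. The corner at $z=0$ is concave, so $-V''\ge g(V)+\mu$ in the sense of distributions.

Apply Lemma \ref{lem-key} to $q(z,\cdot)=f_K(w_{V(z)})$. By \eqref{gam} and the maximum principle, $U\le V-\mu/\kappa$. By \eqref{fix},
\[
W=w_V-(V-U)h\le w_V-\frac\mu\kappa\min h .
\]
Hence, for large $a$, the function $\overline u=R[f_K(w_{V(\hat Z-s)})]$ satisfies $\overline u\le w_{V(\hat Z-s)}$. It follows that $(K-\Lcal)\overline u\ge f_K(\overline u)$. Thus $\overline u$ is a stationary supersolution of \eqref{eq}.

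Since $V\ge V_0>0$, we have $\inf U>0$ and $W\ge Uh$. For $z\le0$ we have $W\ge1+(U-1)h$, and $U(-\infty)=\av{f_K(w_2)h}/\kappa>1$. So, for large $a$, $\overline u$ is bounded below by a positive constant, and exceeds $1$ when $Z-s$ is sufficiently negative. It therefore dominates a given front-like datum when $s$ is large. Since $V(z)<U^*+\eps$ for large $z$, statement (i) follows by comparison.

\medskip
(ii) For $V\in[-1,1]$, let $w^0_V=-1$ and $w_V^{n+1}=Vh+Gf_K(w_V^n)$. These functions are Lipschitz and nondecreasing in $V$, and they increase uniformly to $w_V$ for each fixed $V$. Set
\[
g_n(V)=\av{f_K(w^n_V)h}-\kappa V,\qquad M_{n,\mu}(V)=\int_0^V(g_n-\mu).
\]
Then $g_n\to g$ boundedly, $g_n(1)\le0$, and $g_n(-1)\ge\av hf(-1)>0$. Moreover, $M\le0<M(U_*)$ on $[-1,0]$.

Fix $\mu<\av hf(-1)$ small and $n$ large. We can arrange that the smallest maximizer $V_0$ of $M_{n,\mu}$ on $[-1,1]$ exceeds $U_*-\eps/2$. We can also arrange that $w^n_{U_*-\eps/2}\ge w_{U_*-\eps}$, because \eqref{fix} gives $w_{U_*-\eps/2}\ge w_{U_*-\eps}+\eps h/2$. Note that $V_0<1$ and $g_n(V_0)=\mu$.

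Define $V(z)=-1$ for $z\ge0$. For $z<0$, let
\[
V'=-\sqrt{2\big(M_{n,\mu}(V_0)-M_{n,\mu}(V)\big)},
\]
so that $V(-\infty)=V_0$. The corner at $0$ is now convex, and $-V''\le g_n(V)-\mu$. Lemma \ref{lem-key}, with $q(z,\cdot)=f_K(w^n_{V(z)})$, gives $U\ge V+\mu/\kappa$. Hence
\[
W=w_V^{n+1}+(U-V)h\ge w_V^n+3\eta,\qquad \eta:=\frac{\mu}{3\kappa}\min h .
\]
Write $\underline w_s=w^n_{V(\hat Z-s)}$. By uniform continuity there is $\ell>0$, independent of $a$, such that for large $a$ and all $s$,
\begin{equation}\label{gain}
\underline u_s:=R[f_K(\underline w_s)]\ge\underline w_{s+\ell}+\eta\ge\underline w_s .
\end{equation}
In particular, $\underline u_s$ is a stationary subsolution.

We have $\sup U<1$ and $W\le1-(1-U)h$. For $z\ge0$ we have $W\le Uh$, and $U(+\infty)<0$. So, for large $a$, $\sup\underline u_s<1$, and $\underline u_s<0$ when $Z-s$ is sufficiently large. A front-like datum therefore lies above some $\underline u_s$, and then $u(t,\cdot)\ge\underline w_s$ for all $t\ge0$.

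Suppose that $u(t,\cdot)\ge\underline w_{s'}$ for all $t\ge t_0$. Duhamel's formula gives
\[
u(t,\cdot)\ge\int_0^{t-t_0}e^{-K\tau}S_\tau f_K(\underline w_{s'})\,d\tau\ge\underline u_{s'}-Ce^{-K(t-t_0)} .
\]
By \eqref{gain}, $u(t,\cdot)\ge\underline w_{s'+\ell}$ for $t\ge t_0+T$, where $T$ is independent of $a$. Iterating, we get $u(t,\cdot)\ge\underline w_{s+\ell(t/T-1)}$. This proves (ii) with $c_1=\ell/T$.

\medskip
(iii) Let $A=2C_0L^2+1$, $\lambda=(8A)^{-1/2}$ and $\Xi=e^{-\lambda Z}(\psi+A)^{1/2}$. Then
\[
\frac{\Lcal\Xi}{\Xi}=\frac{1-\rho}{2(\psi+A)}-\frac{|\nabla\psi|^2}{2(\psi+A)^2}+\Big|\frac{\nabla\psi}{2(\psi+A)}-\lambda\nabla Z\Big|^2\le\frac{1-\rho}{2(\psi+A)}+2\lambda^2\rho\le1 .
\]
We may assume $\eps\le\delta_0$. Then $\eps/2+Ce^{(1+K)t}\Xi$ is a supersolution, and it dominates the datum for large $C$. Take $c_2=(1+K)/\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor}}]
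For (i), note that $w_\eps\le\eps$ when $\eps\le\delta_0$, since this constant is a supersolution of \eqref{fix}.

For (ii), maximality at $1$ forces $g(1^-)\ge0$. By \eqref{gam}, the uniform limit $w\le1$ of $w_{1-\eps}$ satisfies $\av{f_K(w)h}\ge\kappa$, so $w\equiv1$. Thus $u\ge1-\delta_0$ for $x\cdot e\le c_1\sqrt{D_e}\,t-C$. By \eqref{stab}, $u\to1$ behind any slower speed. In the same way, Theorem \ref{thm-sel}(iii) gives $u\to0$ ahead of any speed larger than $c_2\sqrt{D_e}$.

For (iii), $g$ is continuous at an interior maximizer. By \eqref{gam} and $h>0$, the ordered one-sided limits of $w_U$ at $U^*$ coincide.
\end{proof}

\section{Quenching: Proof of Theorem \ref{thm-q}}\label{sec-q}

Let $\tilde f(u)=-f(1-u)$ be the reaction for $1-u$, and let $\tilde M$ be the associated function \eqref{M}.

\begin{lemma}\label{lem-qu}
If $M<0$ and $\tilde M<0$ on $(0,1]$, then the flow quenches $f$ for all large $a$.
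\end{lemma}

\begin{proof}
Apply Corollary \ref{cor}(i) to $u$ in the direction $e$, and to $1-u$ in the direction $-e$. The interface of every front-like solution stays in a fixed slab, which excludes moving waves.

The proof of Theorem \ref{thm-sel}(i) provides a stationary supersolution with positive infimum, which exceeds $1$ far behind and is at most $\delta_0$ far ahead. Applied to $1-u$, it provides a subsolution with the mirror properties. After a shift, these barriers are ordered, so there is a stationary solution between them with values in $[0,1]$. By \eqref{stab} it is front-like.
\end{proof}

Put $\ell=L/(2\pi)$ and rescale the cells to $(0,\pi)^2$. We consider stream functions whose level sets $\{|H|=r\}$, $0<r<1$, are closed curves, one in each cell, with all cells congruent. Set
\[
p(r)=\oint_{\{H=r\}}|\nabla H|,\qquad T(r)=\oint_{\{H=r\}}\frac1{|\nabla H|}.
\]
Then $w=w_U$ is a function of $r=|H|$, and \eqref{cell} reads
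\begin{equation}\label{ode}
pw'(r)=\ell^2\int_r^1Tf(w),\qquad w(0)=U,\qquad g(U)=\frac{pw'(0)}{\pi^2\ell^2}.
\end{equation}
For $H_0=\sin x_1\sin x_2$, a direct computation gives
\[
T(r)=4\int_0^{\pi/2}\big(1-(1-r^2)\sin^2\vartheta\big)^{-1/2}d\vartheta,\qquad p(r)=2\int_{\{H_0>r\}}H_0 .
\]
Both functions are decreasing. Also $T(r)\sim4\ln(1/r)$ as $r\to0$, and $p(r)\asymp1-r$.

\begin{proof}[Proof of Theorem {\rm\ref{thm-q}(i)}]
For $0<U<\theta$ we have $0\le w_U\le U$, so $g(U)<0$.

For $\beta<U<1$, consider $E=pw'^2/(2\ell^2T)+F(w)$. Equation \eqref{ode} gives
\[
E'=-\frac{(pw')^2(pT)'}{2\ell^2(pT)^2}\ge0,
\]
so $E\ge F(U)>0$. We have $E=F(w)$ at every interior critical point of $w$, and also at $r=1$. Hence $w\ge U$ everywhere, and $g(U)>0$.

Now let $s=\int_0^rp^{-1}$ and $A(s)=pT$, so that $w_{ss}+\ell^2A(s)f(w)=0$. Choose $s_\ell\to0$ with $\ell^2s_\ell^2A(s_\ell)=1$, and set $y=s/s_\ell$. Then
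\[
w_{yy}+A_\ell(y)f(w)=0,\qquad A_\ell(y)=\frac{A(s_\ell y)}{A(s_\ell)},\qquad w_y(0)=\pi^2\ell^2s_\ell\,g(U).
\]
Since $A(s)\sim C\ln(1/s)$ as $s\to0$, we have $A_\ell\to1$ in $L^1_{loc}[0,\infty)$. The solutions are therefore precompact in $C^1_{loc}[0,\infty)$, and their limits solve $w''+f(w)=0$.

If $\beta<U<1$, a limit takes values in $[U,1]$. It is concave and tends to $1$, so $w'(0)=\sqrt{2(F(1)-F(U))}$.

If $0<U<\beta$, fix $U'\in(U,\beta)$. Choose a small $\eta>0$ with $F(u)<F(\eta)$ on $(\eta,U']$. There is $y_0$ such that the solution of the limit equation with $w(y_0)=\eta$ and $w'(y_0)=0$ decreases on $[0,y_0]$ from $(U+U')/2$ to $\eta$. The solution with coefficient $A_\ell$ and the same data at $y_0$ is uniformly close to it. Extended by $\eta$ for $y\ge y_0$, this is a supersolution, so it lies above $w_U$.

Every limit of $w_U$ thus stays below $U'<\beta$, and below $\eta$ for large $y$. It is eventually convex and tends to $0$. Hence $w'^2=-2F(w)$, the derivative never vanishes, and $w'(0)=-\sqrt{-2F(U)}$.

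By bounded convergence, $\pi^2\ell^2s_\ell M$ converges uniformly to a function $\hat M$. This function decreases on $(0,\beta)$, increases on $(\beta,1)$, and satisfies $\hat M(0)=0$ and $\hat M(1)=\sqrt2J$. Recall that $g<0$ on $(0,\theta)$ and $g>0$ on $(\beta,1)$ for every $L$. For large $L$ we conclude that $U_*=1$ if $J>0$, and that $M<0$ on $(0,1]$ if $J<0$.

The primitive of $\tilde f$ is negative on $(0,1]$. For $\tilde f$, the argument of the case $U<\beta$ therefore applies to all $U\in(0,1)$, and $\tilde M<0$ on $(0,1]$ for large $L$. Corollary \ref{cor}(ii) and Lemma \ref{lem-qu} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm-q}(ii)}]
We deform $H_0$ so that each cell consists of a well-mixed core and a thin rim. Set
\[
\eps=\delta_0/3,\qquad m=\max_{[0,1]}|f|,\qquad r_0=\ell^{-3/2},\qquad \mu=C_2\ell^{-1/2},
\]
where $C_2$ is a large constant and $\ell$ is then taken large. Let $\eta>0$ be small, depending on $\ell$.

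Take a segment crossing all the curves $\{H_0=r\}$ with $2r_0\le r\le1-\eta$. Enclose it in two concentric homothetic ellipses $E'\Subset E\Subset\{H_0>r_0\}$, so thin that $E$ contains none of these curves. Let $\Theta$ be a smooth area-preserving twist which is the identity in $E'$ and outside $E$, and makes $n$ full turns in between. Use $H=H_0\circ\Theta^{-1}$, reflected to the other cells.

Then (H2) holds, $T$ is unchanged, and $p$ is unchanged on $(0,r_0)$. The level curves with $2r_0\le r\le1-\eta$ have length at least $cn-C$. By the Cauchy--Schwarz and isoperimetric inequalities,
\begin{equation}\label{iso}
p(r)T(r)\ge({\rm length})^2\ge4\pi\int_r^1T .
\end{equation}
We choose first $\eta$ and then $n$ so that
\begin{equation}\label{core}
\ell^2\mu\int_{2r_0}^1\frac1{p(r)}\int_r^1T\ dr\le\eps .
\end{equation}

Let $q=m$ on $(0,2r_0)$ and $q=-\mu$ on $(2r_0,1)$. Define $\overline w$ by $p\overline w'=\ell^2\int_r^1Tq$ and $\overline w(1)=\eps$. Since $\int_0^{2r_0}T=o(\mu)$, the function $\overline w$ decreases, and $\overline w(0)\ge c\,\ell^2\mu r_0=cC_2\ge1$.

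By \eqref{core}, $\eps\le\overline w\le2\eps$ on $(2r_0,1)$. There $f(\overline w)\le-\gamma_0\eps\le-\mu$. Thus $f(\overline w)\le q$ everywhere, so $\overline w$ is a supersolution of \eqref{ode}. It follows that $w_U(2r_0)\le2\eps$ for all $U\in[0,1]$.

If $g(U)\ge0$, then \eqref{ode} and \eqref{iso} give
\[
U-w_U(2r_0)\le C\ell^2m\Big(\int_0^{2r_0}T\Big)^2=O(\ell^{-1}\ln^2\ell),
\]
so $U<3\eps$. On the other hand, for $0<U\le3\eps=\delta_0$ we have $0\le w_U\le U$ and $g(U)<0$. Hence $g<0$ on $(0,1]$.

Only $m$, $\gamma_0$ and $\delta_0$ were used, so the same holds for $\tilde f$. Lemma \ref{lem-qu} applies.
\end{proof}

\section{Higher dimensions: Proof of Theorem \ref{thm-3d}}\label{sec-3}

Write $x=(x_1,x')$, and let $\mathbb D_r$ now denote balls centered at $0$ in the torus $\R^{N-1}/L\Z^{N-1}$. By \eqref{stab}, there is a small $\delta>0$ such that
\begin{equation}\label{3a}
\eps|\phi_0'|+f(\phi_0)-f(\phi_0+s)\ge\gamma_0\delta\quad\hbox{for }\delta\le s\le2\delta,
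\end{equation}
and such that the mirror inequality holds for $\phi_0-s$. Let $m=\max_{[0,1]}|f|$.

Let $\zeta_s\ge0$ have minimum zero and solve
\[
-\Delta\zeta_s=(2m+\gamma_0\delta)\big(\one_{\mathbb D_s}-\av{\one_{\mathbb D_s}}\big).
\]
Then $\zeta_s\to0$ uniformly as $s\to0$. Let $\mathcal G\ge0$ be the periodic Green function with pole at $0$. It is unbounded because $N-1\ge2$. Choose successively $s$, $\nu$ and $r<s$ small, so that $\zeta=\zeta_s+\nu\mathcal G$ satisfies, away from the pole,
\[
\zeta\le\delta\ \hbox{ and }\ -\Delta\zeta\ge-\gamma_0\delta\ \hbox{ outside }\mathbb D_s,\qquad -\Delta\zeta\ge2m\ \hbox{ in }\mathbb D_s,\qquad \zeta>1\ \hbox{ on }\overline{\mathbb D_r}.
\]

Take $B=b(x')e_1$, where $b$ is smooth, has zero mean, and equals $c_0-c$ outside $\mathbb D_r$. Set
\[
\overline u=\min\big\{1,\ \phi_0(x_1-(c+\eps)t)+\delta+\zeta(x')\big\}.
\]
Where $\overline u<1$ we have $x'\notin\mathbb D_r$, and
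\[
\overline u_t-\Lcal\overline u-f(\overline u)=\eps|\phi_0'|-\Delta\zeta+f(\phi_0)-f(\overline u).
\]
This is nonnegative outside $\mathbb D_s$ by \eqref{3a}, and inside $\mathbb D_s$ because $-\Delta\zeta\ge2m$. So $\overline u$ is a supersolution.

Any pulsating wave lies below a translate of $\overline u$. For $x'\notin\mathbb D_s$, we have $\overline u\le3\delta<1$ far ahead of $x_1=(c+\eps)t$. The speed of the wave is therefore at most $c+\eps$. The lower bound follows in the same way from the subsolution $\max\{0,\phi_0(x_1-(c-\eps)t)-\delta-\zeta\}$.

Taking $c=-c_0$ and $\eps<|c_0|$ leaves no wave with the sign of $c_0$, whereas \eqref{speed} would provide one for small $L$. More generally, since $D_{e_1}\ge1$, choosing $c$ of the sign opposite to $c_0$ rules out every wave with that sign at any period.\qed

\end{document}
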